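\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\X}{\mathcal{X}}
\newcommand{\A}{\mathcal{A}(1)}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\aug}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Kh}{\widetilde{Kh}}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\Arf}{Arf}

\begin{document}
\title[Khovanov cohomology and real $K$-theory]{Khovanov cohomology, real $K$-theory,\\ and torsion in the concordance group}
\author{Claude}
\date{Autonomous unpublished manuscript}

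\begin{abstract}
Lewark and Lobb asked whether sliceness obstructions from quantum knot cohomology can detect knots of finite concordance order. We construct one that does.

To every link we associate a finite module over connective real $K$-theory whose mod $2$ cohomology is reduced Khovanov cohomology. This gives Khovanov cohomology a new action of $\Sq^1$ and $\Sq^2$. The module of a slice knot has a trivial summand, whereas the figure-eight knot gives the Joker, a class of order two. The same obstruction applies to a topologically slice knot. We determine the action for all alternating knots and deduce a positivity property of their Jones polynomials.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{History}

Rasmussen \cite{Ras} used Lee's deformation \cite{Lee} of Khovanov cohomology \cite{Kho} to define a homomorphism from the smooth concordance group $\mathcal{C}$ to the integers. Lewark and Lobb \cite{LL1} found that $\mathfrak{sl}(n)$ cohomology with a separable potential gives further homomorphisms, and also sliceness obstructions which are not additive. A real-valued homomorphism vanishes on torsion. They therefore proposed, in the last section of their paper, to use non-additive quantum obstructions to prove that a knot of finite order in $\mathcal{C}$ is not slice.

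Other non-additive obstructions come from the Lipshitz--Sarkar homotopy type \cite{LS1,LS2}, from equivariant $\mathfrak{sl}(n)$ cohomology \cite{LL2}, and from local equivalence groups \cite{DLS}. Lipshitz \cite{Lip} has recently found $2$-torsion in these algebraically defined groups, and Sano \cite{San2} has studied concordance through $y$-ified Khovanov cohomology. We know of no earlier example in which such an obstruction is shown to be non-trivial on a knot of finite order. The first candidate, the figure-eight knot, is invisible to the invariants of \cite{LL1,LL2,LS2} because it is squeezed \cite{FLL}.

Our starting point is Lee's potential $x^2-1$, taken over the integers. Modulo $2$ the algebra $\Z[x]/(x^2-1)$ becomes Khovanov's. It is also the real representation ring of $\Z/2$. We shall see that the whole cube of resolutions is a cube of representation rings, so that it lifts to equivariant $K$-theory.

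Write $ko$ for connective real $K$-theory. The mod $2$ cohomology $H^*X$ of a $ko$-module $X$ is a module over the $8$-dimensional algebra $\A$ generated by $\Sq^1$ and $\Sq^2$ (see Subsection~\ref{ss:conv}).

\begin{theorem}\label{thm:main}
To an oriented link $L$ one can associate a finite $ko$-module $\X(L)$, well defined up to equivalence, with
\[ H^i\X(L)\;\cong\;\bigoplus\nolimits_j \Kh{}^{i,j}(L;\F). \]
The unknot gives $ko$, mirror images give dual modules, and connected sums of knots give smash products over $ko$.
\end{theorem}

\begin{theorem}\label{thm:cob}
For every knot $K$ we have $\X(K)_\Q\simeq ko_\Q$. A smooth connected oriented cobordism of genus $g$ between knots $K_0$ and $K_1$ gives $ko$-module maps
\[ \X(K_0)\longrightarrow\X(K_1)\longrightarrow\X(K_0) \]
whose composite is rationally multiplication by $4^g$. In particular, if $K$ is slice then $ko$ is a summand of $\X(K)$, and the $\A$-module $H^*\X(K)$ has a summand $\F$ in degree $0$.
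\end{theorem}

Consider finite $ko$-modules $X$ with $X_\Q\simeq ko_\Q$. Call two of them \emph{locally equivalent} if there are maps in both directions whose composite is rationally the identity. The classes form a group $\mathfrak{L}$ under the smash product. The inverse of $X$ is its dual, since the trace $ko\to X\wedge_{ko}X^\vee\to ko$ is the Euler characteristic $1$. By the two theorems, $K\mapsto\X(K)$ is a homomorphism $\mathcal{C}\to\mathfrak{L}$.

Let $J=\Sigma^{-2}\A/\A\Sq^3$ be the $5$-dimensional module known as the \emph{Joker}.

\begin{theorem}\label{thm:torsion}\hfill
\begin{enumerate}[(i)]
\item The figure-eight knot has $H^*\X(4_1)\cong J$, and its class in $\mathfrak{L}$ has order two.
\item For every knot, $KO\wedge_{ko}\X(K)\simeq\Sigma^{4\Arf(K)}KO$. Hence every negative amphichiral knot of Arf invariant one has order two in $\mathfrak{L}$.
\item The topologically slice pretzel knot $P(-3,5,7)$ is non-trivial in $\mathfrak{L}$.
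\end{enumerate}
\end{theorem}

For alternating knots the action can be determined completely. Let $I\subset\A$ be the augmentation ideal, and interpret negative tensor powers by duality.

\begin{theorem}\label{thm:alt}
If $K$ is an alternating knot of signature $\sigma$ then, up to free summands,
\[ H^*\X(K)\;\cong\;(\Sigma^{-1}I)^{\otimes(-\sigma/2)}\otimes J^{\otimes\Arf(K)}. \]
\end{theorem}

\begin{corollary}\label{cor:jones}
The Jones polynomial of an alternating knot of signature zero satisfies
\[ V_K(-t)=p(t)+(1+t)(1+t^2)(1+t^3)\,r(t), \]
where $p=1$ if $\Arf(K)=0$, where $p=t^{-2}+t^{-1}+1+t+t^2$ if $\Arf(K)=1$, and where all coefficients of $r\in\Z[t^{\pm1}]$ are non-negative.
\end{corollary}

The divisibility in the corollary follows from classical evaluations of $V_K$; the point is the positivity.

Let us mention the closest earlier constructions. Hu, Kriz and Kriz \cite{HKK} refined Khovanov cohomology to a module over connective $K$-theory. Their refinement is subsumed by that of Lipshitz and Sarkar, and ours is different (Question~\ref{q:LS}). Our use of the Tait graph is close in spirit to Bloom's description of odd Khovanov cohomology \cite{Blo}. The periodic $K$-theory of representation spheres was computed by Karoubi \cite{Kar}, and Lee's complex over $\Z$ was used for concordance by Sano \cite{San1}. The behavior of $4_1$ parallels its behavior in involutive knot Floer homology \cite{HM}.

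\subsection{A motivating example}\label{ss:example}

Table~\ref{tab} lists the dimensions of the mod $2$ reduced Khovanov cohomology of three small knots.

\begin{table}[ht]
\begin{tabular}{c|cccccccc}
$i$ & $-3$ & $-2$ & $-1$ & $0$ & $1$ & $2$ & $3$ & $4$\\\hline
$6_1$ &   & 1 & 1 & 2 & 2 & 1 & 1 & 1\\
$4_1$ &   & 1 & 1 & 1 & 1 & 1 &   &  \\
$6_3$ & 1 & 2 & 2 & 3 & 2 & 2 & 1 &
\end{tabular}
\medskip
\caption{Dimensions in cohomological degree $i$.}\label{tab}
\end{table}

The algebra $\A$ has dimensions $1,1,1,2,1,1,1$ in degrees $0,\dots,6$. Delete one class of degree $0$ from the row of the slice knot $6_1$, and exactly this sequence remains. The deleted class is the summand promised by Theorem~\ref{thm:cob}.

The figure-eight knot also has a class $x_0$ in degree $0$, but it does not split off. We shall show in Subsection~\ref{ss:revisit} that the five classes are joined as follows:
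\begin{equation}\label{eq:joker}
x_{-2}\xrightarrow{\Sq^2}x_0\xrightarrow{\Sq^2}x_2,\qquad
x_{-2}\xrightarrow{\Sq^1}x_{-1}\xrightarrow{\Sq^2}x_1\xrightarrow{\Sq^1}x_2 .
\end{equation}
This is the Joker. The row of the amphichiral knot $6_3$ is the sum of a Joker and a free module.

\subsection{Summary}

In Section~\ref{sec:def} we define $\X(L)$ and prove Theorem~\ref{thm:main}. Theorems~\ref{thm:cob} and~\ref{thm:torsion} are proved in Section~\ref{sec:slice}, and Theorem~\ref{thm:alt} in Section~\ref{sec:alt}. Section~\ref{sec:more} compares the obstruction with others.

Two limitations should be stated. We reach the goal proposed in \cite{LL1} with a new invariant, and make no claim about the particular invariants defined there. Also, each knot in our examples was already known not to be slice. What is new is the structure on Khovanov cohomology that detects them.

\subsection{Conventions}\label{ss:conv}

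Links are non-empty, and the positive trefoil has signature $-2$. We ignore the quantum grading unless we say otherwise.

Every group $G$ is an elementary abelian $2$-group, with character group $\widehat G$. A character $\chi$ is regarded as a real line, with unit sphere $S(\chi)$ and one-point compactification $S^\chi$. Characters are multiplied as characters and added as representations. We work with genuine $G$-spectra \cite{LMS}. Finite $G$-sets are then self-dual, and there are dual cofiber sequences
\begin{equation}\label{eq:cof}
S(\chi)_+\to S^0\to S^{\chi},\qquad S^{-\chi}\to S^0\to S(\chi)_+ .
\end{equation}
By $ko_G$ we mean the connective cover of $KO_G$. We use the following standard facts \cite{Seg,Ati,Joa}.

\begin{enumerate}[(K1)]
\item $ko_G$ is a commutative ring spectrum. It restricts to $ko_H$ for $H\le G$, and it receives inflation ring maps from quotients of $G$.
\item $\pi^H_*ko_G=\Z[\widehat H]\otimes\pi_*ko$. So for a finite $G$-set $T$, the $ko$-module $(ko_G\wedge T_+)^G$ is free on the irreducible real $G$-bundles over $T$. A map of $G$-sets induces the direct image of bundles (\emph{transfer}), and its dual induces the pull-back (\emph{restriction}).
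\item $KU_G\wedge S^W\simeq\Sigma^{\dim W}KU_G$ as $KU_G$-modules if $W$ has a complex structure. The same holds for $KO_G$ if the representation $W$ lifts to $\mathrm{Spin}(W)$.
\end{enumerate}

For a $ko$-module $X$, let $H^iX$ be the group of homotopy classes of $ko$-module maps $X\to\Sigma^iH\F$. The $ko$-module endomorphisms of $H\F$ form the algebra $\A$, and $H^*(ko\wedge Z)=H^*(Z;\F)$ with its usual action; see \cite{Bak}. The elements $Q_0=\Sq^1$ and $Q_1=[\Sq^1,\Sq^2]$ square to zero. The homology of a module with respect to $Q_i$ is its \emph{Margolis homology}.

\section{The \texorpdfstring{$ko$}{ko}-module of a link}\label{sec:def}

\subsection{Tait graphs and representation spheres}

Let $D\subset\mathbb{R}^2\subset S^2$ be a link diagram. Color it as a checkerboard so that $\infty$ is black. Cut the black regions into discs along disjoint arcs which miss $\infty$ and the crossings. No arcs are needed if $D$ is connected, but superfluous arcs are allowed.

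The resulting \emph{Tait graph} $\Gamma$ has a vertex for each disc, and its edge set is $E=E_+\sqcup E_-\sqcup E_0$. Each cutting arc gives an edge in $E_0$. A crossing gives an edge in $E_+$ if its $0$-smoothing separates the two black corners, and an edge in $E_-$ otherwise.

Let $G$ be the group of functions $h$ from the vertices to $\{\pm1\}$ which equal $1$ on the disc containing $\infty$. A vertex $v$ gives a character $\chi_v(h)=h(v)$. An edge $e$ from $u$ to $v$ gives the character $\chi_e=\chi_u\chi_v$.

A \emph{state} is a set $s$ with $E_0\subseteq s\subseteq E$. Let $B_s\subset S^2$ be the union of the discs with one band for each $e\in s$. The curves $\partial B_s$ run through the resolutions of $D$. Put $n(s)=|s\cap E_+|-|s\cap E_-|$. For an orientation $\oo$ of $D$, write $n(\oo)$ for the value of $n$ on the oriented resolution.

\begin{definition}
Let $Y_e=S^{\pm\chi_e}$ for $e\in E_\pm$, and let $Y_e=S(\chi_e)_+$ for $e\in E_0$. We set
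\[ X(\Gamma)=\Big(ko_G\wedge\bigwedge_{e\in E}Y_e\Big)^{G},\qquad \X(D,\oo)=\Sigma^{-n(\oo)}X(\Gamma). \]
\end{definition}

The group $\Lambda=\widehat G\times\{\pm1\}^E$ acts on $X(\Gamma)$ up to homotopy. Characters act as elements of $\pi_0^Gko_G$. The generator $\eps_e$ of the $e$-th factor $\{\pm1\}$ acts on $Y_e$ through the map $-1$ of the line $\chi_e$.

The sequences \eqref{eq:cof} filter $\bigwedge Y_e$ with subquotients $\Sigma^{n(s)}(T_s)_+$, where $T_s=\prod_{e\in s}S(\chi_e)$. By (K2), $X(\Gamma)$ is a finite cell $ko$-module. Its cellular chain complex is a cube with the group $M_s=KO_G(T_s)$ in degree $n(s)$. Transfer and restriction are transposes of one another in the bases of irreducible bundles. So the cellular \emph{cochain} complex has the same groups $M_s$, and up to sign its differential is restriction $M_s\to M_{s\cup e}$ for $e\in E_+$ and transfer $M_{s\cup e}\to M_s$ for $e\in E_-$. In both cases it runs from the $0$-smoothing to the $1$-smoothing.

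Let $P_s=\widetilde H_0(\partial B_s;\F)$. We write it multiplicatively, as the group of products of an even number of circles.

\begin{lemma}\label{lem:cube}
There are isomorphisms $M_s\cong\Z[P_s]$ with the following properties. Each element of $\Lambda$ acts as the product of the circles through some points of $D$ which do not depend on $s$. A restriction or transfer which merges two circles is $\Lambda$-linear with $1\mapsto1$. One which splits a circle into $Z'$ and $Z''$ is $\Lambda$-linear with $1\mapsto1+Z'Z''$.
\end{lemma}

\begin{proof}
We use coefficients in $\F$. Each point of $T_s$ has stabilizer $G_s=\bigcap_{e\in s}\ker\chi_e$, and $\widehat{G_s}=\widetilde H_0(B_s)$. The set of orbits is $\{\pm1\}^s/G=H^1(B_s)$. An irreducible bundle is given by an orbit and a character of $G_s$. So $\Lambda$ acts on the basis of $M_s$ through a simply transitive action of $\widetilde H_0(B_s)\oplus H^1(B_s)$. Let $1\in M_s$ be the trivial line bundle on the orbit of $(1,\dots,1)$.

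Let $W_s$ be the closure of $S^2\setminus B_s$. Excision and duality give
\[ \widetilde H_0(B_s)\oplus H^1(B_s)\cong H_1(W_s,\partial W_s)\oplus H_1(B_s,\partial B_s)\cong H_1(S^2,\partial B_s)\cong P_s . \]
Under this isomorphism $\chi_v$ is represented by the points where $D$ meets a path from $\infty$ to $v$ which avoids the bands. The element $\eps_e$ is represented by the two corners at one end of the band $e$.

Let $e\notin s$. If $e$ joins two components of $B_s$, then it merges two circles and $\chi_e$ is non-trivial on $G_s$. Restriction sends $1$ to $1$, and transfer sends $1$ to $1+\chi_e$. Otherwise $e$ splits a circle, by planarity, and $\chi_e$ is trivial on $G_s$. Restriction then sends $1$ to $1+\eps_e$, and transfer sends $1$ to $1$. In the first case $\chi_e$ is the product of the two circles involved, and in the second case $\eps_e$ is.
\end{proof}

\begin{proposition}\label{prop:kh}
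$H^i\X(D,\oo)\cong\bigoplus_j\Kh{}^{i,j}(D;\F)$.
\end{proposition}

\begin{proof}
Choose a base point on $D$. The reduced Khovanov group of $s$ has a generator $x_Z$ for each circle $Z$, with $x_Z^2=0$, and with $x_Z=0$ for the circle through the base point. The substitution $Z=1+x_Z$ identifies it with $\F[P_s]$. The merge maps agree with Khovanov's. Khovanov's split map multiplies by $x_{Z'}+x_{Z''}=Z'(1+Z'Z'')$, so it differs from ours by the unit $Z'$.

We remove this unit as follows. Each component of $B_s$ not containing $\infty$ has an outer boundary circle. Let $o_s$ be the product of these circles. Compare $o_s$ with $o_{s\cup e}$ after identifying all circles which meet the band $e$ with a single circle $Z$. They differ by $Z$ if $e$ joins two components of $B_s$, and otherwise they agree. Let $u_s$ be the product of $o_s$ with the circles through a chosen corner of each band $e\in s\cap E_+$. Along the differential, $u_s$ is unchanged by merges and changes by $Z$ under splits. So multiplication by the units $u_s$ is an isomorphism of complexes. On both sides the oriented resolution lies in degree $0$.
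\end{proof}

\subsection{The rational splitting}

The next statement is the analogue of Lee's theorem. Let $O(D)$ be the set of orientations of $D$ up to overall reversal.

\begin{proposition}\label{prop:lee}
There is a splitting $X(\Gamma)_\Q\simeq\bigvee_{\oo\in O(D)}\Sigma^{n(\oo)}ko_\Q$, and $\Lambda$ acts on the summands by distinct characters. If $w$ denotes the winding number of $(D,\oo)$ around a region, then on the summand of $\oo$:
\begin{itemize}
\item $\chi_v$ acts by $(-1)^{w(v)/2}$;
\item $\eps_e$ acts by $-1$ exactly if $w$ differs modulo $4$ on the two white sides of $e$.
\end{itemize}
\end{proposition}

\begin{proof}
Split $X(\Gamma)_\Q$ by the characters of $\Lambda$. A character is a pair $(h,z)$, where $h\in G$ and $z$ is the set of edges with $\eps_e=-1$. Put $U(h)=\{e:\chi_e(h)=1\}$. By the proof of Lemma~\ref{lem:cube}, the character $(h,z)$ occurs in $M_s\otimes\Q$ exactly if $z$ is a mod $2$ cycle of $\Gamma$ and $z\subseteq s\subseteq U(h)$, and then it occurs once. These states form a subcube, all of whose edge maps are non-zero. So the summand is contractible unless the subcube is a single vertex, that is, unless $z$ is a cycle and $z\cup E_0=U(h)$. In that case it is $\Sigma^{n(U(h))}ko_\Q$.

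A cycle $z$ divides the white regions into two classes. Label these by $1$ and $3$, and label a black region by $0$ or $2$ according as $h=1$ or $h=-1$. The condition $z\cup E_0=U(h)$ says that the black labels are well defined, and that at each crossing exactly one pair of opposite corners has equal labels. Such $\Z/4$-labelings are precisely the winding numbers modulo $4$ of orientations of $D$. Exchanging $1$ and $3$ reverses the orientation. Finally, $U(h)$ is the oriented resolution, since the oriented smoothing joins the corners with equal labels.
\end{proof}

We call these summands the \emph{Lee summands}.

\subsection{Invariance}

Two systems of cutting arcs are related by adding and removing arcs, that is, by contracting non-loop edges of $E_0$ and the reverse. To describe a Reidemeister move, first cut the black regions along the boundary of the disc in which it takes place. The move then becomes one of the following \cite{Kau2}.
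\begin{itemize}
\item[(Ia)] Add a loop of type $\pm$.
\item[(Ib)] Add a new vertex, joined to an old one by an edge of type $\pm$.
\item[(IIa)] Add two parallel edges of opposite types.
\item[(IIb)] Replace an edge of $E_0$ by a path of two edges of opposite types.
\item[(III)] Replace a triangle of types $(+,+,-)$ by a three-pointed star, each of whose edges has the type opposite to that of the side facing it.
\end{itemize}
The mirror image of (III) is a composite of these moves, just as the braid relation implies the relation between the inverse generators. Because of the cuts, the old vertices involved in a move are distinct and do not contain $\infty$.

\begin{proposition}\label{prop:inv}
Each of these moves induces an equivalence of the modules $X(\Gamma)$ up to suspension. It matches the Lee summands of corresponding orientations.
\end{proposition}

\begin{proof}
For a non-loop edge $e\in E_0$ we have $S(\chi_e)=G/\ker\chi_e$, and $\ker\chi_e$ is the group of $\Gamma/e$. The Wirthm\"uller isomorphism gives $X(\Gamma)\simeq X(\Gamma/e)$. Move (Ia) is a suspension, and (IIa) is the equivalence $S^\chi\wedge S^{-\chi}\simeq S^0$.

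The other moves add one vertex. Write $G=G'\times C$, where $G'$ is the old group, and let $\rho$ be the character of the new vertex. Let $\alpha,\beta,\gamma\in\widehat{G'}$ be the characters of its neighbors, as far as they occur. Put $k=ko_{G'}$, and consider the $k$-module
\[ \Phi(Y)=(ko_G\wedge Y)^C . \]
We have $\Phi(Y\wedge Y')\simeq\Phi(Y)\wedge Y'$ for any finite $G'$-spectrum $Y'$. So it is enough to compute $\Phi$ on the edges at the new vertex.

By (K2), $\Phi(S^0)$ is the free $k$-module on $1$ and $\rho$. The subgroup $\ker(\rho\alpha)$ projects isomorphically to $G'$. Therefore $\Phi(S(\rho\alpha)_+\wedge Y)\simeq k\wedge Y|_{\rho=\alpha}$. The transfer $k\to\Phi(S^0)$ sends $1$ to $1+\rho\alpha$. The restriction $\Phi(S^0)\to k$ sends $1$ to $1$ and $\rho$ to $\alpha$. Both maps are split, so \eqref{eq:cof} gives $\Phi(S^{\pm\rho\alpha})\simeq k$. This is (Ib). Note that $\Phi(S^{\rho\alpha})$ is generated by the inclusion $S^0\to S^{\rho\alpha}$.

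For (IIb), let $H=\ker(\beta\gamma)\le G'$, so that $S(\beta\gamma)=G'/H$. The lines $\rho\beta$ and $\rho\gamma$ coincide on $H\times C$. Their identification is an element of $\pi_0^H\Phi(S^{\rho\gamma-\rho\beta})$, and it defines a $k$-module map
\[ \theta\colon k\wedge S(\beta\gamma)_+\longrightarrow\Phi(S^{\rho\gamma-\rho\beta}). \]
We claim that $\theta$ is an equivalence. By the cofiber sequence $S(\infty\beta\gamma)_+\to S^0\to S^{\infty\beta\gamma}$, it suffices to check this after restricting to $H$ and after smashing with $S^{\infty\beta\gamma}$.

Over $H$, the map $\theta$ goes from $k\vee k$ to $\Phi(S^0)$. Its first component is $1$. Conjugation by an element of $G'\setminus H$ negates the identification of the two lines, so the second component is the class of the map $-1$ on $S^{\rho\beta}$. Taking degrees on fixed sets shows that this class is $-\rho\beta$. The elements $1$ and $-\rho\beta$ form a basis, as required.

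Smashing with $S^{\infty\beta\gamma}$ kills the source of $\theta$. The target is the fiber of the restriction
\[ k\simeq\Phi(S^{\rho\gamma})\longrightarrow\Phi(S(\rho\beta)_+\wedge S^{\rho\gamma})\simeq k\wedge S^{\beta\gamma}. \]
This map is induced by the inclusion $S^0\to S^{\beta\gamma}$, so the target is killed too. This proves the claim.

For (III), use the fiber sequence
\[ \Phi(S^{\rho\gamma-\rho\beta-\rho\alpha})\longrightarrow\Phi(S^{\rho\gamma-\rho\beta})\xrightarrow{\ \mathrm{res}\ }k\wedge S^{\alpha\gamma-\alpha\beta}. \]
The composite $\mathrm{res}\circ\theta$ is defined by the identification of $\alpha\beta$ with $\alpha\gamma$ over $H$. So it is the smash product of $k$ with
\[ S(\beta\gamma)_+\simeq S(\beta\gamma)_+\wedge S^{\alpha\gamma-\alpha\beta}\longrightarrow S^{\alpha\gamma-\alpha\beta}. \]
By \eqref{eq:cof} we obtain
\[ \Phi(S^{\rho\gamma-\rho\beta-\rho\alpha})\simeq\Sigma^{-1}k\wedge S^{\beta\gamma+\alpha\gamma-\alpha\beta}, \]
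which is move (III).

All these equivalences commute with $\chi_v$ for the vertices common to both graphs, and with $\eps_e$ for the edges not involved in the move. By Proposition~\ref{prop:lee}, the eigenvalues of these operators determine the winding numbers modulo $4$ outside the disc of the move, up to an overall sign. They therefore determine the class of the orientation in $O(D)$. So corresponding Lee summands are matched.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The normalization of $\X(D,\oo)$ puts the Lee summand of $\oo$ in degree $0$. So $\X(L)=\X(D,\oo)$ is a link invariant by Proposition~\ref{prop:inv}. Its cohomology is given by Proposition~\ref{prop:kh}. The round unknot has one vertex and no edges, and gives $ko$.

Mirroring replaces $Y=\bigwedge Y_e$ by its dual $Y^\vee$. Evaluation, followed by taking the coefficient of the trivial character, gives a pairing
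\[ (ko_G\wedge Y)^G\wedge_{ko}(ko_G\wedge Y^\vee)^G\longrightarrow ko . \]
It is perfect when $Y$ is an orbit, because irreducible characters are orthonormal. Hence it is perfect for every finite $Y$.

A connected sum has as Tait graph the union of the two graphs along the vertex at $\infty$. Then $G=G_1\times G_2$ and $Y=Y_1\wedge Y_2$. The external product $X(\Gamma_1)\wedge_{ko}X(\Gamma_2)\to X(\Gamma)$ is an equivalence, again because this holds for orbits. The number $n(\oo)$ changes sign under mirroring and is additive under connected sum.
\end{proof}

\section{The sliceness obstruction}\label{sec:slice}

\subsection{Cobordisms}

\begin{proof}[Proof of Theorem~\ref{thm:cob}]
The first assertion is Proposition~\ref{prop:lee}. Present the cobordism by a movie. No frame is empty, since the cobordism is connected.

To each elementary step, of Euler characteristic $c$, we assign a map $f$ and a map $\bar f$ in the opposite direction with the following property. The components of $f$ and $\bar f$ between two Lee summands vanish unless the two orientations come from an orientation of the step. When they do, the product of the two components is $2^{-c}$.

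For a Reidemeister move or a change of cutting arcs, we use the equivalence of Proposition~\ref{prop:inv} and its inverse.

A saddle adds or deletes an edge $e\in E_0$. We use the restriction and the transfer induced by $S^0\to S(\chi_e)_+\to S^0$. Both are $\Lambda$-linear, if $\eps_e$ acts trivially where $e$ is absent. So they only connect summands with the same character, and this character must have $\chi_e=\eps_e=1$. This says that the orientation extends over the saddle. The two composites are $1+\chi_e$ and $1+\eps_e$, and both equal $2$ on such a summand.

A birth in a white region adds an isolated vertex $v$. A birth in a black region adds a loop $e\in E_0$. In either case $X$ is replaced by $X\vee X$, and the new operator $\chi_v$ or $\eps_e$ exchanges the two copies. Its two eigenspaces correspond to the two orientations of the new circle. For a birth and its reverse we use the inclusion of the first copy and the projection onto it. On each eigenspace the product of the components is $1/2$.

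Normalize every frame by the orientation that it inherits from the cobordism, so that all maps have degree $0$. Compose the maps $f$ to get $F\colon\X(K_0)\to\X(K_1)$, and the maps $\bar f$ to get $\bar F$. Rationally, $F$ is a sum over sequences of Lee summands, one in each frame. A sequence contributes only if it comes from an orientation of the whole surface. There is just one of these up to reversal. The same holds for $\bar F$. The Euler characteristics of the steps add up to $-2g$, so $\bar FF=4^g$ rationally.

If $K_0$ is the unknot and $g=0$, then $\bar FF$ is the element $1$ of $\pi_0ko=\Z$. So $ko$ is a retract of $\X(K_1)$.
\end{proof}

We do not need, and do not claim, that $F$ is independent of the movie.

\subsection{Inverting the Bott class}

For finite $Y$ we have $KO\wedge_{ko}(ko_G\wedge Y)^G\simeq(KO_G\wedge Y)^G$, since this is true for orbits. The same holds for $KU$. Let $\rho$ be the sign character of $C=\Z/2$, and put
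\[ X_n=(ko_C\wedge S^{n\rho})^C . \]
For $n\ne0$ this is the module of the torus link $T(2,n)$. The representation $4\rho$ lies in $SU(2)$, so it is spin, and (K3) gives
\begin{equation}\label{eq:per}
KO\wedge_{ko}X_{n+4}\simeq\Sigma^4KO\wedge_{ko}X_n .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:torsion}(ii)]
A pass move changes the four crossings at which one antiparallel pair of strands crosses over another. By Kauffman \cite{Kau1}, pass moves turn a knot into the unknot if its Arf invariant is $0$, and into the trefoil if it is $1$. The formula holds for the trefoil by \eqref{eq:per}, as $X_{-1}\simeq ko$. So it suffices to prove that $KO\wedge_{ko}\X(K)$ is unchanged by a pass move.

We may assume that the central square of the move is white, since sliding a strand across the move exchanges the colors there. The four crossings then form a cycle in $\Gamma$, with alternating types and with $\chi_1\chi_2\chi_3\chi_4=1$. The move changes the representation by $2(\chi_1-\chi_2+\chi_3-\chi_4)$, which has virtual dimension $0$. It is the difference of $2(\chi_1+\chi_2+\chi_3+\chi_4)$ and $4(\chi_2+\chi_4)$. Both of these lie in $SU(4)$, so both are spin, and (K3) applies. The oriented resolution contains either all four bands or none of them. As the types alternate, $n(\oo)$ does not change. This proves the formula.

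We have $\pi_1KO\neq0=\pi_1\Sigma^4KO$. So $ko$ is not a retract of $\X(K)$ when $\Arf(K)=1$. If $K$ is negative amphichiral then $K\#K$ is slice, and the class of $\X(K)$ has order two.
\end{proof}

We record the complex version for Section~\ref{sec:alt}. For an $\ell$-component link put $P(L)=\widetilde H_0(L;\F)$, a group of order $2^{\ell-1}$.

\begin{lemma}\label{lem:KU}
Suppose that $E_0=\varnothing$. Then $\pi_*(KU\wedge_{ko}X(\Gamma))$ is free of rank one over $\pi_*KU\otimes\Z[P(L)]$. Up to signs, $\widehat G$ acts through a surjection $\widehat G\to P(L)$.
\end{lemma}

\begin{proof}
A reference orientation identifies $O(D)$ with the character group of $P(L)$. Let $P(L)$ act on each Lee summand by the corresponding character. By Proposition~\ref{prop:lee}, $\chi_v$ acts up to sign as the sum of those components which wind an odd number of times around $v$. Since $E_0=\varnothing$, we have $z=U(h)$ for each Lee summand, so the $\chi_v$ distinguish the summands. Hence $\widehat G\to P(L)$ is onto.

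A crossing change alters the representation by $\pm2\chi_e$. By (K3) it changes $KU\wedge_{ko}X(\Gamma)$, with its $\widehat G$-action, only by a suspension. So we may assume that $L$ is an unlink. The equivalences of Proposition~\ref{prop:inv} respect Lee summands, so they commute rationally with $P(L)$. It remains to consider $\ell$ round circles side by side. Their Tait graph has one vertex and $\ell-1$ loops in $E_0$, and its module is $ko\wedge P(L)_+$.
\end{proof}

\subsection{The motivating example revisited}\label{ss:revisit}

\begin{lemma}\label{lem:hopf}
The module $X_2$ of the Hopf link is the cone of $\eta\colon\Sigma ko\to ko$. So $H^*X_2$ has one class in degree $0$ and one in degree $2$, joined by $\Sq^2$.
\end{lemma}

\begin{proof}
By \eqref{eq:cof} and $X_{\pm1}\simeq ko$, there are cofiber sequences
\[ ko\to X_2\to\Sigma^2ko,\qquad \Sigma^{-2}ko\to X_{-2}\to ko . \]
Since $\pi_{-1}KO=\pi_{-3}KO=0$, the second gives $\pi_{-3}(KO\wedge_{ko}X_{-2})=0$. By \eqref{eq:per}, $\pi_1(KO\wedge_{ko}X_2)=0$. So the $2$-cell of $X_2$ is attached by the non-zero element $\eta$ of $\pi_1ko$.
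\end{proof}

Let $a,b,c$ be the non-trivial characters of the Klein four-group $G$, and put
\[ X_{p,q,r}=(ko_G\wedge S^{pa+qb+rc})^G . \]
This is $X(\Gamma)$ for a triangle with multiple edges, the Tait graph of the pretzel link $P(p,q,r)$. On $\ker c$ we have $a=b$. So \eqref{eq:cof} gives a cofiber sequence
\begin{equation}\label{eq:pretzel}
X_{p,q,r-1}\longrightarrow X_{p,q,r}\longrightarrow\Sigma^rX_{p+q},
\end{equation}
and similarly for the other two indices.

\begin{proof}[Proof of Theorem~\ref{thm:torsion}(i)]
We have $\X(4_1)=\Sigma^{-2}X_{2,1,1}$, and $H^*X_{2,1,1}$ has one class in each degree from $0$ to $4$. There are cofiber sequences
\[ X_{2,1,0}\to X_{2,1,1}\to\Sigma X_3,\qquad X_{1,1,1}\to X_{2,1,1}\to\Sigma^2X_2 . \]
Here $X_{2,1,0}\simeq X_2$ by move (Ib). The modules $X_3$ and $X_{1,1,1}$ belong to trefoils, so they have $3$-dimensional cohomology. Counting dimensions, both sequences are short exact in cohomology.

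By Lemma~\ref{lem:hopf}, the first sequence shows that $\Sq^2$ is non-zero from degree $0$ to degree $2$. The second shows that it is non-zero from degree $2$ to degree $4$. The Adem relation $\Sq^2\Sq^2=\Sq^1\Sq^2\Sq^1$ forces the remaining arrows of \eqref{eq:joker}. So the module is the Joker. It is cyclic, so it has no summand $\F$, and $\X(4_1)$ is non-trivial in $\mathfrak{L}$. Its order is two because $4_1\#4_1$ is slice.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torsion}(iii)]
The knot $K=P(-3,5,7)$ has trivial Alexander polynomial, so it is topologically slice \cite{FQ}. Its oriented resolution contains all the bands, so $\X(K)=\Sigma^{-9}X_{-3,5,7}$.

The module $X_{-3,5,0}$ has no cells above dimension $5$. By \eqref{eq:pretzel}, $H^*X_{-3,5,6}$ therefore vanishes above degree $8$. So $H^9\Sigma^7X_2\to H^9X_{-3,5,7}$ is onto. By Lemma~\ref{lem:hopf}, every class in $H^0\X(K)$ lies in the image of $\Sq^2$. Hence there is no summand $\F$ in degree $0$.
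\end{proof}

\section{Alternating knots}\label{sec:alt}

In this section $\Gamma$ is a connected plane graph with $E=E_+$, so its diagram is connected and alternating. Let $b$ be the first Betti number of $\Gamma$, and let $\ell$ be the number of components of the link $L$.

Reduced Khovanov cohomology of such a link is supported on a single diagonal, and its dimension is the determinant, which is the number of spanning trees of $\Gamma$ \cite{Lee,MO}. We use two consequences.

First, suppose that $e$ is neither a loop nor a bridge. Then the map $\phi$ in the cofiber sequence
\begin{equation}\label{eq:skein}
X(\Gamma/e)\xrightarrow{\ \phi\ }X(\Gamma\setminus e)\longrightarrow X(\Gamma)
\end{equation}
vanishes in mod $2$ cohomology, by counting spanning trees.

Second, $\widehat G$ acts trivially on $H^*X(\Gamma)$. Indeed, a character acts as a product of operators $1+x_Z$. Each $x_Z$ changes the quantum degree and preserves the cohomological degree, so it acts as zero.

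\begin{proposition}\label{prop:margolis}
The $Q_0$-homology of $H^*X(\Gamma)$ has dimension $2^{\ell-1}$. The $Q_1$-homology has Poincar\'e polynomial $t^{b+\ell-1}(1+t^{-2})^{\ell-1}$.
\end{proposition}

\begin{proof}
We work dually, with homology. Let $(R,\varpi)$ be $(H\Z_{(2)},2)$ for $Q_0$, and $(ku/2,v_1)$ for $Q_1$, where $v_1$ is the Bott class, of degree $2$. Let $N(\Gamma)$ be the quotient of $\pi_*(R\wedge_{ko}X(\Gamma))$ by its $\varpi$-torsion. It is free of rank $2^{\ell-1}$ over $\pi_*R$, by Proposition~\ref{prop:lee} and Lemma~\ref{lem:KU}. The $\varpi$-Bockstein spectral sequence has first differential $Q_i$ and converges to $N/\varpi$. So the Margolis homology has dimension at least $2^{\ell-1}$, and in the case of equality it is $N/\varpi$.

\emph{The lattice $N$.} Suppose that the proposition holds for $\Gamma$, and take $R=ku/2$. Put $d=b+\ell-1$. By Lemma~\ref{lem:KU}, the degree $d$ part $W$ of $N[v_1^{-1}]$ is free of rank one over $\F[P(L)]$. Let $\aug$ be the augmentation ideal of $\F[\widehat G]$. We claim that
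\begin{equation}\label{eq:lattice}
N_{d-2j}=v_1^{-j}\aug^jW\qquad\text{for } j\ge0 .
\end{equation}
The Poincar\'e polynomial shows that both sides have dimension $\sum_{i\ge j}\binom{\ell-1}{i}$. In particular $N_d=W$. Since $\aug$ kills mod $2$ homology, we have $\aug N\subseteq v_1N$. This gives the inclusion $\supseteq$, and hence equality.

\emph{The induction.} We induct on the number of edges. A single vertex gives $ko$. Adding a loop suspends $X$ and raises $b$ by one. Contracting a bridge does not change $X$, by the computation for move (Ib). So let $e$ be neither a loop nor a bridge.

The sequence \eqref{eq:skein} is then short exact in mod $2$ homology, and gives a long exact sequence in Margolis homology. The map $\phi\colon N(\Gamma/e)\to N(\Gamma\setminus e)$ is divisible by $\varpi$. By the inductive hypothesis and the description of $Q_i$ as a Bockstein, the connecting map is the reduction of $\phi/\varpi$ modulo $\varpi$. One of the three links has one more component than each of the other two, so there are three cases.

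(1) \emph{It is the link of $\Gamma$.} The long exact sequence bounds the dimension above by $2^{\ell-1}$. So equality holds and the connecting map is zero. For $Q_1$ the Poincar\'e polynomial is
\[ (t^{b+\ell-3}+t\cdot t^{b+\ell-2})(1+t^{-2})^{\ell-2}. \]

(2) \emph{It is the link of $\Gamma/e$.} We show that $\phi/\varpi$ is onto. For $Q_0$, the reverse saddle $\bar\phi$ satisfies $\phi\bar\phi=2$ on $N(\Gamma\setminus e)$, because every orientation of that link extends over the saddle. For $Q_1$, counting ranks shows that $\phi$ is onto after inverting $v_1$. It is $\widehat G$-linear, and the numbers $d$ of its source and target are $b+\ell$ and $b+\ell-2$. By \eqref{eq:lattice}, its image is $v_1N(\Gamma\setminus e)$. The Poincar\'e polynomial is therefore
\[ t\,\big(t^{b+\ell}(1+t^{-2})^{\ell}-t^{b+\ell}(1+t^{-2})^{\ell-1}\big). \]

(3) \emph{It is the link of $\Gamma\setminus e$.} We show that $\phi/\varpi$ is injective modulo $\varpi$. For $Q_0$ we have $\bar\phi\phi=2$ as before. For $Q_1$, the source and target both have $d=b+\ell-1$. Counting ranks shows that $\phi\colon W\to W'$ is injective, where $W\cong\F[P]$ and $W'\cong\F[P']$. As $\phi$ is $\widehat G$-linear, $P$ is the quotient of $P'$ by a single element $p\ne1$, and $\phi$ is multiplication by $1+p$ up to a unit. Hence $\phi^{-1}(\aug^{j+1}W')=\aug^jW$ for all $j$. Now \eqref{eq:lattice} gives the injectivity. The Poincar\'e polynomial is therefore
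\[ t^{b+\ell-1}(1+t^{-2})^{\ell}-t^{b+\ell-3}(1+t^{-2})^{\ell-1}. \]

In each case the $Q_0$-homology has dimension $2^{\ell-1}$, and the displayed polynomial equals $t^{b+\ell-1}(1+t^{-2})^{\ell-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alt} and Corollary~\ref{cor:jones}]
Choose an alternating diagram of $K$, and place $\infty$ so that $E=E_+$. By Proposition~\ref{prop:margolis}, both Margolis homologies of $H^*\X(K)$ are one-dimensional. The $Q_0$-class lies in degree $0$, by Proposition~\ref{prop:lee}. The $Q_1$-class lies in degree $b-n(\oo)$, which equals $-\sigma$ by the Gordon--Litherland formula \cite{GL}.

Adams and Priddy \cite{AP} proved that a finite $\A$-module whose two Margolis homologies are one-dimensional is, up to free summands, of the form $\Sigma^a(\Sigma^{-1}I)^{\otimes m}\otimes J^{\otimes\epsilon}$ with $\epsilon\in\{0,1\}$. The Margolis classes of this module lie in degrees $a$ and $a+2m$. So $a=0$ and $m=-\sigma/2$. Taking dimensions gives $\det K\equiv\pm5^{\epsilon}\pmod 8$. Since $\Arf(K)=0$ exactly when $\det K\equiv\pm1\pmod8$ \cite{Lev}, we get $\epsilon=\Arf(K)$.

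If $\sigma=0$, then $H^*\X(K)$ is the direct sum of a free module with $\F$ or $J$. Its Poincar\'e polynomial is $V_K(-t)$, and that of $\A$ is $(1+t)(1+t^2)(1+t^3)$. The coefficients of $r$ count the free summands.
\end{proof}

\section{Further examples}\label{sec:more}

We now test the new invariant against some natural guesses.

\begin{question}\label{q:LS}
Is $\X(L)$ the smash product of $ko$ with the reduced Lipshitz--Sarkar spectrum?
\end{question}

No. That spectrum splits according to the quantum grading \cite{LS1}. The two classes of the Hopf link have different quantum degrees, yet our $\Sq^2$ joins them by Lemma~\ref{lem:hopf}.

\begin{question}
Is the class of $\X(K)$ in $\mathfrak{L}$ determined by the Arf invariant, the signature and the invariants of \cite{LL1}?
\end{question}

No. Let $\kappa(K)$ be the degree of the generator of $\pi_*(ku/2\wedge_{ko}\X(K))$ modulo $v_1$-torsion. This is an analogue of Ballinger's invariant \cite{Bal}. By Lemma~\ref{lem:KU}, the maps in a local equivalence become equivalences over $KU$. So $\kappa$ depends only on the class in $\mathfrak{L}$.

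The sum of three positive trefoils has $\kappa=6$, by Section~\ref{sec:alt}. The torus knot $T(3,4)$ has no Khovanov cohomology above degree $5$, so it has $\kappa\le5$. Both knots have Arf invariant $1$ and signature $-6$. Both are positive of genus $3$, so all invariants of \cite{LL1} agree on them \cite[\S2.2]{LL1}.

\begin{question}
Why is the dimension of reduced Khovanov cohomology of a slice knot so often $1$ modulo $8$?
\end{question}

This congruence was a folk conjecture for ribbon knots, disproved in \cite{DGHMW}. Over $\F$, Theorem~\ref{thm:cob} offers an explanation. For a slice knot we have $H^*\X(K)=\F\oplus M$. If both Margolis homologies of $H^*\X(K)$ have the least possible dimension, namely one, then those of $M$ vanish. In that case $M$ is free \cite{AM}, and its dimension is divisible by $8$.

\begin{question}
Can $\X$ show that the Conway knot is not slice?
\end{question}

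No. The group $G$ and the characters $\chi_e$ of a connected diagram depend only on the cycle matroid of $\Gamma$. Mutation preserves this matroid and the types of the edges. So $\X$ is invariant under mutation of knots, and the Conway knot has a slice mutant.

\section{Outlook}

The torsion that we detect is also seen by the Arf invariant. Theorem~\ref{thm:alt} shows that among alternating knots the $\A$-action sees no more. The natural next step is to look for \textbf{torsion with vanishing Arf invariant}, and in particular topologically slice torsion, among knots with larger Margolis homology. Cables and Whitehead doubles of the figure-eight knot would also be worth computing.

We have not lifted the \textbf{quantum grading}. We expect it to survive as a filtration of $\X(L)$, with $\Sq^k$ having a leading term of bidegree $(k,2k)$.

Finally, the algebra $\Z[x]/(x^n-1)$ of Gornik's potential is the complex representation ring of $\Z/n$. We do not know whether this leads to a $K$-theoretic refinement of \textbf{$\mathfrak{sl}(n)$ cohomology}.

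\end{document}
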